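# Normalizable Harmonic Forms on Nahm Moduli Spaces, Cuspidal Local Systems, and the Dyon Spectrum of SL(2,Z) Duality

Claude

*Autonomous unpublished manuscript*

**Abstract**

SL(2,Z) duality requires the centred moduli space of $r$ monopoles to carry one normalizable harmonic form for each electric charge mod $r$ that is prime to $r$. This space is one of a family of moduli spaces of Nahm's equations, labelled by a compact group and two poles. We determine the normalizable harmonic forms on every member of the family. There are none unless the poles are conjugate, and then they are classified by Lusztig's cuspidal local systems on the corresponding nilpotent orbit. For SU($r$) with irreducible poles, cuspidality is coprimality, and we obtain the predicted spectrum in every charge. For other groups we find new bound states, including exactly one for each of $G_2$, $F_4$, $E_7$ and $E_8$.

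---

Electric-magnetic duality of N=4 gauge theory predicts a bound state of $r$ monopoles whenever the electric charge is prime to $r$. Sen [1] translated this into a statement about normalizable harmonic forms on the strongly centred moduli space $M_r^0$, and constructed the required form for $r=2$. Segal and Selby [2] showed topologically that at least the predicted forms exist for all $r$. Hitchin [3] showed that all such forms have middle degree, and proved uniqueness for $r=2$. The coprime case was treated by Fritzsch, Kottke and Singer [4], and the case $r=3$ by Kottke and Rochon [5], in both cases using an announced compactification of the moduli space.

The space $M_r^0$ is a moduli space of Nahm's equations for SU($r$), with an irreducible pole at each end of an interval [6]. The same equations make sense for any compact group and any two poles [7,8,9]. In this paper we shall find all normalizable harmonic forms in this generality, without using an asymptotic expansion of the metric. The answer is expressed through Lusztig's generalized Springer correspondence [10]. Cuspidal data have been proposed by Eager as labels for the vacuum sectors of two dimensional maximally supersymmetric Yang-Mills theory, whose unitary case was studied by Koloğlu [12]. For principal poles the variety is the universal centralizer, whose ordinary cohomology has been studied by Jin [13].

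Let $K$ be a compact simply connected Lie group with complexification $G$, and fix an invariant inner product on $\mathfrak k$. Nahm's equations for $T_0,\dots,T_3:(0,\ell)\to\mathfrak k$ are
$$\nabla T_1+[T_2,T_3]=0\ \text{ and cyclic},\qquad \nabla=\frac{d}{ds}+[T_0,\cdot\,]. \tag{1}$$
Let $\rho$ and $\rho'$ be triples in $\mathfrak k$ obeying $[\rho_1,\rho_2]=\rho_3$ and cyclic. For $a=1,2,3$ we require $T_a=\rho_a/s+O(1)$ at $s=0$ and $T_a=\rho_a'/(s-\ell)+O(1)$ at $s=\ell$, with $T_0$ regular. We divide by gauge transformations which are trivial at both ends.

With the $L^2$ metric, the quotient $M_\ell(\rho,\rho')$ is a complete hyperkähler manifold [8], with complex structures $I_a$ and Kähler forms $\Omega_a$. Write $M=M_1$. The rescaling $T(s)\to\ell T(\ell s)$ identifies $M_\ell$ with $M$, with the metric of $M$ divided by $\ell$.

Put $e=\rho_2+i\rho_3$ and $h=2i\rho_1$. Let $O_e$ be the nilpotent orbit of $e$, and $S=e+\ker{\rm ad}(\rho_2-i\rho_3)$ its Slodowy slice. Primes denote the same objects for $\rho'$. The complex dimension of $M$ is $n=2m=\dim S+\dim S'$.

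The element $e$ is called *distinguished* if the centralizer $A$ of $\rho$ in $K$ is finite. In that case $Z_G(e)$ is the semidirect product of $A$ and a unipotent group, so representations of $A$ are the same as equivariant local systems on $O_e$. The group $A$ acts on $M$ by gauge transformations at $s=0$.

A simple equivariant perverse sheaf on the nilpotent cone is *cuspidal* if all its proper parabolic restrictions vanish. An irreducible local system is cuspidal if its intersection complex is. We shall use the following results of Lusztig [10] (see also [11]).

(a) The simple objects fall into blocks, labelled by a Levi subgroup $L$ and a cuspidal local system on a nilpotent orbit $O_L\subset\mathfrak l$. Each cuspidal object is a block by itself. Cuspidal local systems live on distinguished orbits, are closed under duality, and are clean: $j_!=j_*$ for the inclusion $j$ of the orbit.

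(b) The cohomology sheaves of a simple object involve only local systems of its own block. Hence all perverse constituents of $j_!E$ and $j_*E$ lie in the block of $E$.

(c) The parabolic restriction to $L$ of a simple object is a non-zero multiple of the cuspidal sheaf labelling its block.

Let $\mathcal H(M)$ be the space of complex $L^2$ harmonic forms. Our result is the following.

**Theorem.** *The space $\mathcal H(M)$ vanishes unless $\rho$ and $\rho'$ are conjugate and $e$ is distinguished. For $\rho=\rho'$ with $e$ distinguished,*
$$\mathcal H(M)\cong\bigoplus_{E\ {\rm cuspidal}}E\otimes E^* \tag{2}$$
*as a representation of $A\times A$. These forms have degree $n$ and obey $*\omega=(-1)^m\omega$. They map isomorphically onto the image of $H^*_c(M)$ in $H^*(M)$.*

With Lusztig's classification of cuspidal local systems [10], this gives the complete list of non-zero cases for simple $K$.

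| $K$ | orbit of $e$ | $\dim\mathcal H(M)$ |
|---|---|---|
| SU($r$) | principal | number of units mod $r$ |
| Sp($k$), $k=j(j+1)/2$ | $(2j,\dots,4,2)$ | 1 |
| Spin($j^2$) | $(2j-1,\dots,3,1)$ | 1 |
| Spin($j(j+1)/2$) | $(2j-1,2j-5,\dots)$, with $t$ parts | $2^{t-1}$ |
| $E_6$ | $E_6(a_3)$ | 2 |
| $G_2,\ F_4,\ E_7,\ E_8$ | $G_2(a_1),\ F_4(a_3),\ E_7(a_5),\ E_8(a_7)$ | 1 |

The proof has three parts. We first show that a non-cuspidal harmonic form would violate an estimate on a second Nahm moduli space, which has a free circle action. We then obtain the forms in (2) from topology. Finally we show that there are no more, by moving any cuspidal form close to one fibre of the complex moment map. Below, $C$ denotes constants independent of $\ell$.

We begin by recalling three standard facts about the moduli spaces [7,8,9]. First, in the gauge $T_0=0$, the difference $T-\rho/s$ is a convergent series in $s^{1/2}$ near the pole. It is fixed by finitely many free coefficients, on which rescaling acts with positive weights. We call these coefficients, at both ends together, the *germ* of the solution. The coefficients of $s^0$ and $s^{1/2}$ lie in the spin $0$ and spin $\frac12$ parts of $\mathfrak k$. Hence $|T_a|^2-|\rho_a|^2/s^2$ has no negative powers of $s$.

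Second, we may cut the interval. Use boldface for pairs, so that $\mathbf G=G\times G$, $\mathbf S=S\times S'$, $\mathbf e=(e,e')$, and so on. Let $N_\ell$ be the moduli space without poles. It carries an action of $\mathbf K$, whose moment map $\mu$ is given by the end values of the $T_a$. Let $\mathbf P$ be the moduli space on two unit intervals, with one pole on each. Then $M_{\ell+2}$ is the hyperkähler quotient of $\mathbf P\times N_\ell$ by $\mathbf K$.

Third, in the complex structure $I_1$ we have
$$N_\ell=\{(g,x,x')\in G\times\mathfrak g\times\mathfrak g:\ x+{\rm Ad}_gx'=0\},\qquad \mathbf P=\mathbf G\times\mathbf S,\qquad M_\ell=\mathbf x^{-1}(\mathbf S). \tag{3}$$
Here $\mathbf x=(x,x')$ is the complex moment map for the action of $\mathbf G$ on $N_\ell$. A complex gauge transformation, equal to 1 at the pole, brings $(T_0+iT_1,\,T_2+iT_3)$ to the form $(h/2s,\ {\rm Ad}(s^{-h/2})x)$. The rescaling $T(s)\to\lambda T(\lambda s)$ multiplies $\mathbf x$ by $\lambda$ and then acts by $\lambda^{-\mathbf h/2}\in\mathbf G$. We write it as $p\to\lambda\cdot p$, and use the same notation for the induced action on $\mathbf S$, which fixes $\mathbf e$.

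Put $R=\sum_{a=1}^3|T_a|^2$. Eq. (1) and its linearization give, for any tangent vector $v$,
$$R''=6|\nabla T|^2,\qquad \langle T,v\rangle'=3\langle\nabla T,v\rangle, \tag{4}$$
where the inner products are summed over $a=1,2,3$. In particular $R$ is convex.

Suppose that $\xi\in\mathfrak k$ commutes with the pole at one end (there is no condition if that end has no pole). Gauge transformations at that end give a triholomorphic Killing field $V_\xi$. It is represented by the infinitesimal gauge transformation $\xi(s)$ which solves $\nabla^2\xi+\sum_a[T_a,[T_a,\xi]]=0$, with end values $\xi$ and $0$. Since $|\xi(s)|^2$ is convex, $|\xi(s)|\le|\xi|$. The covariant derivative of $V_\xi$ along $v$ is the horizontal projection of $[\xi(s),v]$. Therefore
$$|\nabla V_\xi|\le C|\xi|,\qquad |V_\xi|^2\ge\int|\nabla\xi(s)|^2ds\ge|\xi|^2/\ell. \tag{5}$$

Call a family of points of the spaces $N_\ell$, $\ell\ge1$, *bounded* if $\mu$ is bounded on it. Call a family in the spaces $M_{\ell+2}$ bounded if its components in $\mathbf P$ stay in a compact set. We shall need the following comparison.

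**(I)** *On bounded families, and for $\gamma$ in a compact subset of $\mathbf G$, the following hold uniformly in $\ell$. The map $\mathbf x$ and the action $(\gamma,p)\to\gamma p$ on $N_\ell$ have bounded differentials. The action moves points a bounded distance and preserves boundedness. The identification $\iota:M_{\ell+2}\to\mathbf x^{-1}(\mathbf S)\subset N_\ell$ and its inverse preserve boundedness and have bounded differentials.*

To prove this, note that $|T|\le C|\mu|$ on $N_\ell$ by convexity. The norm $|V_\xi|$ is a minimum over all extensions $\xi(s)$. Taking one which falls linearly to zero over a length $1/(2+2|\mu|)$, we get $|V_\xi|^2\le C|\xi|^2(1+|\mu|)$. This bounds $d\mu$, and shows that $1+|\mu|$ grows at most exponentially along the flow of $I_1V_\xi$. By (5) the derivative of this flow also grows at most exponentially. The statements about $N_\ell$ follow.

A point of $M_{\ell+2}$ is represented by $((\gamma,\mathbf x),p)\in\mathbf P\times N_\ell$, and $\iota$ sends it to $\gamma^{-1}p$. So $\iota$ preserves boundedness and has bounded differential.

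Conversely, suppose that $\gamma^{-1}p$ is bounded. Modulo $\mathbf K$ we may write $\gamma=\exp(it_0\xi)$, with $|\xi|=1$ and $t_0\ge0$. Follow $\exp(it\xi)$, starting from $((1,\mathbf x),\gamma^{-1}p)$. The $\xi$ component of the total real moment map is bounded at $t=0$ and vanishes at $t=t_0$. It changes monotonically at the rate $|V_\xi|^2$, which is at least 1 by (5) applied to $\mathbf P$. Hence $t_0\le C$.

Finally, a tangent vector to $\mathbf x^{-1}(\mathbf S)$ lifts to the complex level set with $\gamma$ held fixed. The lift has bounded norm, and the quotient norm is no larger. This proves (I).

We next construct a potential. In what follows $J$ runs over $1,I_1,I_2,I_3$.

**(II)** *There is a smooth function $\Phi\ge1$ on $M$ such that*
$$\sum_J{\rm Hess}\,\Phi(Jv,Jv)=6|v|^2,\qquad |d\Phi|^2\le5\Phi. \tag{6}$$

Let $\phi$ be the finite part of $\int_0^1R\,ds$. Rotating $(T_2,T_3)$, with a compensating gauge transformation at the poles, is an isometry which fixes $\Omega_1$ and rotates $\Omega_2,\Omega_3$. Its moment map is the finite part of $\frac12\int(|T_2|^2+|T_3|^2)$. Indeed the only boundary terms are $\langle\rho_1,v_1(0)\rangle$ and its analogue at $s=1$, and these vanish by the expansion at the poles.

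Such a moment map is a Kähler potential for $I_2$ [14]. With our normalization its Hessian $H$ obeys $H(v,v)+H(I_2v,I_2v)=|v|^2$. Summing over the three axes gives the first part of (6) for $\phi$.

Let $w$ be the function with $w(0)=w(1)=0$, having slope $1$ on $[0,\frac18]\cup[\frac78,1]$ and slope $-\frac13$ in between. By (4), $\int\langle w'T+3w\nabla T,v\rangle=0$. Hence
$$d\phi(v)=\int\langle Z,v\rangle,\qquad Z=(2+w')T+3w\nabla T,$$
and $Z$ is bounded at the poles. Using (4) again,
$$|Z|^2=\big(3+(1-w')^2\big)R+\big(6wR+\tfrac32w^2R'\big)'. \tag{7}$$
The boundary terms cancel the divergence of $3\int R$, and so
$$|d\phi|^2\le3\phi+\tfrac{16}9\int_{1/8}^{7/8}R.$$

Let $y(s)$ be the finite part of $\int_0^sR$. Integrating (7) over $(0,s)$ with $w(s)=s$ gives $(s^2y)''\ge0$. Since $s^2y=-|\rho|^2s+O(s^3)$, it follows that $y\ge-|\rho|^2/s$. The same holds at the other end, so $\int_{1/8}^{7/8}R\le\phi+C$. Since $3+\frac{16}9<5$, we may take $\Phi$ to be $\phi$ plus a large constant. This proves (II).

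The margin between 5 and 6 in (6) gives a Hardy inequality, by an argument in the style of Donnelly and Fefferman and of Gromov [16]. We need it for Witten's deformed differential [15]. Let $f$ be zero, or a real multiple of ${\rm Re}\langle\xi,x\rangle$ with $\xi$ commuting with $\rho$. Then $f$ is the $\Omega_2$ moment map of a triholomorphic Killing field. Put $d_f=e^{-f}de^f$ and $\Delta_f=d_fd_f^*+d_f^*d_f$.

**(III)** *If a compactly supported form $u$ has no component of type $(m,m)$ with respect to $I_2$, then*
$$\|\Phi^{-1/2}u\|^2\le C\big(\|d_fu\|^2+\|d_f^*u\|^2\big), \tag{8}$$
*where $C$ depends only on $m$.*

We have $\Delta_f=\Delta+|df|^2+2\,{\rm Hess}\,f$, where the traceless Hessian acts on forms as a derivation. As an endomorphism the Hessian commutes with $I_2$ and anticommutes with $I_1$ and $I_3$. So $\Delta_f$ preserves the type with respect to $I_2$. It also commutes with exterior multiplication $\Theta$ by the $(0,2)$ form $\Omega_3-i\Omega_1$, and with $\Theta^*$. After complex conjugation if necessary, we may assume that $u$ has pure type $(p,q)$ with $q\ne m$.

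Put $\vartheta=I_3\,d\log\Phi$. Up to constant factors, the $(2,0)+(0,2)$ part of $d\vartheta$ is $Q(I_3\cdot,\cdot)$, where $Q(v,v)=\sum_J{\rm Hess}\log\Phi\,(Jv,Jv)$. By (6), $Q$ has the eigenvalue $6/\Phi-|d\Phi|^2/\Phi^2$ on the quaternionic line through ${\rm grad}\,\Phi$, and $6/\Phi$ on its complement.

Let $\mathsf n\in\{0,1,2\}$ count the antiholomorphic indices along that line. The part of $[d\vartheta\wedge,\Theta^*]$ which preserves type is then a non-zero constant times
$$\frac1\Phi\Big(6(q-m)-\frac{|d\Phi|^2}{\Phi}(\mathsf n-1)\Big).$$
This operator is definite, and at least $1/\Phi$ in absolute value. Therefore
$$\|\Phi^{-1/2}u\|^2\le C\,|\langle[d\vartheta\wedge,\Theta^*]u,u\rangle|.$$

Now substitute $d\vartheta\wedge=d_f\,\vartheta\wedge+\,\vartheta\wedge d_f$, integrate by parts, and use $|\vartheta|\le C\Phi^{-1/2}$. The right side is at most $C\|\Phi^{-1/2}u\|$ times the sum of the norms of $d_fu$, $d_f^*u$, $d_f\Theta^*u$ and $d_f^*\Theta u$. Since $\Theta$ and $\Theta^*$ are bounded and commute with $\Delta_f$, each of these norms is at most $C\langle\Delta_fu,u\rangle^{1/2}$. This proves (III).

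By completeness, (8) extends to the common $L^2$ domain of $d_f$ and $d_f^*$. For $f=0$ it shows that $L^2$ harmonic forms have type $(m,m)$. They are primitive, since $\Omega_2\wedge\omega$ is harmonic of a forbidden degree. Hence $*\omega=(-1)^m\omega$, as in [3].

**(IV)** *Suppose that $\xi\neq0$ commutes with $\rho$, and let $f={\rm Re}\langle\xi,x\rangle$. For all real $t$ and all compactly supported $n$-forms $v,v'$ on $M$,*
$$\Big|\int v\wedge v'\Big|\le C\Big(\|\Phi^{1/2}e^{-tf}dv\|\,\|e^{tf}v'\|+\|e^{-tf}v\|\,\|\Phi^{1/2}e^{tf}dv'\|\Big). \tag{9}$$

We first show that $\Delta_{tf}$ has no $L^2$ kernel for $t\ne0$. For large $|t|$ this follows from (5), which gives $\Delta_{tf}\ge ct^2-C|t|$ with $c>0$. Next, $f$ is pluriharmonic for $I_1$. By the Kähler identities [17], $\Delta_{tf}$ is twice the Laplacian of $\bar\partial+t\,\partial f\wedge$. Multiplication of $(p,q)$ forms by $t^p$ is a bounded isomorphism between the complexes with parameters $1$ and $t$. So the reduced $L^2$ cohomology, and with it the kernel, is the same for all $t\ne0$.

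It follows that $a=e^{-tf}v$ splits as $a_1+a_2$, with $a_1$ in the closure of the range of $d_{tf}$ and $a_2$ in the closure of the range of $d_{tf}^*$. Every element of the latter range is $d_{tf}^*\beta$ for a $d_{tf}$-closed form $\beta$ of degree $n+1$. By (8),
$$|\langle a,d_{tf}^*\beta\rangle|\le C\|\Phi^{1/2}d_{tf}a\|\,\|d_{tf}^*\beta\|.$$
Thus $\|a_2\|\le C\|\Phi^{1/2}e^{-tf}dv\|$.

Split $a'=e^{tf}v'$ in the same way, using $d_{-tf}$. Stokes' theorem gives $\int a_1\wedge a_1'=0$, and (9) follows. The case $t=0$ follows by continuity. Note that (9) holds on $M_\ell$ with the same constant, if $\Phi$ is replaced by $\Phi/\ell$.

For $\omega\in\mathcal H(M)$, put $t=0$ in (9) and take for $v$ and $v'$ large cutoffs of $\omega$ and $*\bar\omega$. Since $\Phi^{1/2}$ grows at most linearly, the right side tends to zero, and so $\omega=0$. Thus $\mathcal H(M)=0$ unless $e$ is distinguished, and the same applies to $e'$. From now on we assume that both are distinguished.

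The space $M$ then has no symmetry of this kind. We shall instead transplant its harmonic forms to a space which has one. The topological input is the following.

**(V)** *Let $E$ be a non-cuspidal irreducible representation of $A$. There are a triple $\rho^0$, with slice $S_0$, and a non-zero $\xi\in\mathfrak k$ commuting with it, having the following property. Put $f={\rm Re}\langle\xi,x\rangle$, $Y=S_0\cap O_e$ and $k=\dim_{\mathbb C}Y$. Then $Y$ carries compactly supported $k$-forms $u,u'$, with coefficients in $E,E^*$, such that $\int u\wedge u'=1$ and*
$$f>-1\ \text{on supp}\,u,\qquad f\ge1\ \text{on supp}\,du,\qquad f<1\ \text{on supp}\,u',\qquad f\le-1\ \text{on supp}\,du'. \tag{10}$$

Let $L\ne G$ and $O_L$ belong to the block of $E$. After conjugation, $\mathfrak l$ is the centralizer of an element $\xi\in\mathfrak k$ generating a circle. Choose $\rho^0$ in $\mathfrak k\cap\mathfrak l$ with $e_0\in O_L$, and put $z=\langle\xi,x\rangle$.

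The intersections of $S_0$ with the nilpotent orbits are symplectic, and $z$ is the Hamiltonian of the circle. So the stratified critical points of $z$ are the fixed points. These are the nilpotent elements of $S_0\cap\mathfrak l$, and $z$ vanishes at all of them.

Let $\mathcal F$ be a simple object of the block. Its restriction to $S_0$ is perverse after a shift. Let $\varphi_z$ be the vanishing cycle functor, which is exact for perverse sheaves [18]. At a fixed point $x$, the circle acts on the Milnor fibre without fixed points. It acts on $x+\mathfrak n$ with the single fixed point $x$, where $\mathfrak n$ is the nilradical of a parabolic with Levi factor $L$. Hence the stalks at $x$ of $\varphi_z\mathcal F$, of $\mathcal F$ and of its parabolic restriction have the same Euler characteristic, up to sign.

By (a) and (c), this number is non-zero at $e_0$ and zero at every other point. A perverse sheaf has non-zero Euler characteristic at generic points of its support. So $\varphi_z\mathcal F$ is non-zero and supported at $e_0$.

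Let $j:Y\to S_0$ be the inclusion. By (b), $\varphi_zj_!E[k]$ and $\varphi_zj_*E[k]$ are also supported at $e_0$. The image of ${}^pH^0j_!E[k]\to{}^pH^0j_*E[k]$ is the intersection complex. By exactness, the natural map
$$H^k(\varphi_zj_!E)_{e_0}\longrightarrow H^k(\varphi_zj_*E)_{e_0} \tag{11}$$
is therefore non-zero.

These complexes are the restrictions to $\{f=0\}$ of $R\Gamma_{\{f\ge0\}}j_!E$ and $R\Gamma_{\{f\ge0\}}j_*E$ [18], since there are no critical points with $z\ne0$. A class on the left of (11) has compact support in $\{f=0\}$, so it extends with compact support to $\{0\le f\le\epsilon\}$ for some $\epsilon>0$. Rescaling multiplies $f$ by $\lambda$. We may therefore take $\epsilon=1$, and rescaling also retracts $\{-1\le f<0\}$ onto $\{f=-1\}$.

It follows that the map
$$H^k_c\big(Y\cap\{-1<f\le1\};E\big)\longrightarrow H^k\big(Y\cap\{|f|\le1\},\,Y\cap\{f=-1\};E\big)$$
is non-zero, because a further restriction to $e_0$ recovers (11). By Lefschetz duality its target is dual to $H^k_c(Y\cap\{-1\le f<1\};E^*)$. Represent two classes with pairing 1 by forms, and extend these with compact support to $Y$. This proves (V).

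**(VI)** *Every irreducible representation of $A$ which occurs in $\mathcal H(M)$ is cuspidal.*

Suppose that orthonormal forms $\omega_i$ span a non-cuspidal representation. Apply (V) to its dual, and let $X_\ell=M_\ell(\rho^0,\rho')$. We shall contradict (9) on $X_\ell$.

The set $\{\gamma\in G:{\rm Ad}_\gamma e\in S_0\}$ is a principal $Z_G(e)$ bundle over $Y$. Since $Z_G(e)/A$ is contractible, it contains a principal $A$ bundle. Let $\widetilde Y$ be the part of the latter over a relatively compact neighbourhood of the supports of $u$ and $u'$.

The slice $S_0$ is transverse to all orbits, so $\{(\gamma,x)\in G\times S:{\rm Ad}_\gamma x\in S_0\}$ submerses to $S$. Hence, for a small invariant neighbourhood $U$ of $e$ in $S$, there is a smooth $A$-equivariant map $\gamma:\widetilde Y\times U\to G$ with $\gamma(y,e)=y$ and ${\rm Ad}_{\gamma(y,x)}x\in S_0$. Since $S$ is complementary to $O_e$ at $e$, the map $(y,x)\to{\rm Ad}_{\gamma(y,x)}x$ is a tubular neighbourhood chart $(\widetilde Y\times U)/A\to S_0$, after shrinking $U$.

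By (3), the formula
$$\Psi(y,p)=\big(\gamma(y,x(p)),1\big)\,p \tag{12}$$
defines an oriented open embedding of $(\widetilde Y\times x^{-1}(U))/A$ into $X_\ell$, where $x^{-1}(U)\subset M_\ell$. Its inverse is given by a formula of the same kind. By (I), both maps have bounded differentials on bounded families, uniformly in $\ell$.

Fix a point $o\in M$. Viewed in $M_\ell$, its germ tends to zero as $\ell\to\infty$. The projection $M_\ell\to\mathbf P/\mathbf K$ does not increase distances. So for small fixed $\delta$ and large $\ell$, the $\delta$-neighbourhoods of $Ao$ in $M_\ell$ form a bounded family inside $x^{-1}(U)$. Let $\chi$ be an invariant cutoff supported there, equal to 1 on the $\delta/2$-neighbourhood, with $|d\chi|\le C$. Using $\Psi$, define forms of middle degree on $X_\ell$ by
$$v=\sum_iu_i\wedge\chi\omega_i,\qquad v'=\sum_iu_i'\wedge\chi*\bar\omega_i .$$

The $L^2$ norm in the middle degree is scale invariant, and the sets $\{\chi=1\}$ exhaust $M$. Hence $\|d\chi\wedge\omega_i\|\to0$ in the metric of $M_\ell$, and $|\int v\wedge v'|\to1$.

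The function $\Phi/\ell$ of $X_\ell$ is bounded on the supports of $v$ and $v'$. Indeed the two end intervals contribute a bounded amount. The middle interval contributes $\int R$, whose square root is a $\mathbf K$-invariant Lipschitz function on $N_{\ell-2}$. This is bounded at $o$, where $|T|$ is at most a constant over the distance to the ends. By (I) and its proof, the middle parts of the points in question lie within a bounded distance of that of $o$, modulo $\mathbf K$.

By compactness, the strict inequalities in (10) hold with a margin $3\eta>0$. Take $U$ so small that $f(\Psi(y,p))$ differs from the value of $f$ at the image of $y$ in $Y$ by less than $\eta$. For fixed $t>0$, letting $\ell\to\infty$ in (9) gives
$$1\le C\,e^{-t(1-\eta)}e^{t(1-2\eta)}=Ce^{-t\eta}.$$
This is false for large $t$, which proves (VI). The same holds for $A'$.

We now turn to existence. By the *cuspidal part* of an object with an action of $A$ we mean the sum of its cuspidal isotypic components. Let $b:G\times S\to\mathfrak g$ be the smooth map $b(g,x)={\rm Ad}_gx$. It is invariant under the action $(g,x)\to(ga^{-1},{\rm Ad}_ax)$ of $A$. All sheaf functors below are derived.

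**(VII)** *The cuspidal part $\mathcal K$ of $b_!\mathbb C$ has zero stalks outside $O_e$. It maps isomorphically to the cuspidal part of $b_*\mathbb C$.*

The complex $\mathcal K$ is equivariant under $G\times\mathbb C^*$, where $t\in\mathbb C^*$ scales $\mathfrak g$ by $t^2$. For any complex $\mathcal F$ with this equivariance, adjunction and the contraction of $S$ to $e$ give, up to a shift,
$${\rm Hom}^*_G(b_!\mathbb C,\mathcal F)=H^*(S,\mathcal F)=\mathcal F_e .$$
Suppose that $\mathcal K$ is non-zero on a $G\times\mathbb C^*$ orbit $j:Q\to\mathfrak g$ other than $O_e$. Taking $\mathcal F=j_*j^*\mathcal K$, we find an equivariant local system $\mathcal E$ on $Q$ such that $(j_*\mathcal E)_e$ has a non-zero cuspidal part. If $Q$ is nilpotent, this contradicts (a) and (b).

Otherwise, let $x=x_s+x_n$ be the Jordan decomposition of a point of $Q$. Put $L=Z_G(x_s)$, a proper Levi subgroup, and $Q'=\mathbb C^*x_s+Lx_n$. For a parabolic $P$ with Levi factor $L$, the map $G\times_P(Q'+\mathfrak n)=G\times_LQ'\to Q$ is a finite covering. Hence $j_*\mathcal E$ is a direct summand of a complex induced from $\mathfrak l$.

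By adjunction, an induced complex has no maps to any shift of a cuspidal intersection complex $IC(E)$. By cleanness, such maps are the same as $A$-maps from the stalk at $e$ to shifts of $E$. This is again a contradiction, and the first claim follows.

For the second claim, grade $\mathfrak g$ by ${\rm ad}\,h$. The grading is even, because $e$ is distinguished. Let $P$ now have Lie algebra $\mathfrak g_{\le0}$, and let $P_u$ be its unipotent radical. The action map $P_u\times S\to e+\mathfrak g_{\le0}$ is an isomorphism [19]. Thus $b$ factors as
$$G\times_{P_u}(e+\mathfrak g_{\le0})\longrightarrow G\times_P(\mathfrak g_2^\circ+\mathfrak g_{\le0})\longrightarrow G\times_P\mathfrak g_{\le2}\longrightarrow\mathfrak g,$$
where $\mathfrak g_2^\circ$ is the open orbit in $\mathfrak g_2$ of the centralizer of $h$. The first map is a covering with group $A$, the second is an open embedding, and the third is proper.

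So it suffices that a cuspidal $E$, restricted to $\mathfrak g_2^\circ$, be clean in $\mathfrak g_2$. This is a result of Lusztig [20], and can be seen as follows. We have $O_e\cap\mathfrak g_{\ge2}=\mathfrak g_2^\circ+\mathfrak g_{>2}$. By cleanness on $\mathfrak g$, the hyperbolic localization of $IC(E)$ for the action $t^{-2}{\rm Ad}(t^h)$ is a shift of the extension by zero of $E|_{\mathfrak g_2^\circ}$. It is pure by Braden's theorem [21], so this extension by zero is an intersection complex. Applying the same to $E^*$ and dualizing proves (VII).

Let $F=\mathbf x^{-1}(\mathbf e)\subset M$. By (3), $F$ is empty unless $\rho$ and $\rho'$ are conjugate. For $\rho=\rho'$ it is a coset of $Z_G(e)$, that is, a copy of $A\times\mathbb C^m$.

The map $x':M\to S'$ is the base change of $b$ to the transverse slice $-S'$. For $\rho=\rho'$, (VII) therefore shows that the cuspidal parts of $x'_!\mathbb C$ and $x'_*\mathbb C$ agree, and are supported at $e$. Hence
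$$H^*(M)_{\rm cusp}=H^*_c(M)_{\rm cusp}=H^*_c(F)_{\rm cusp}=\mathbb C[A]_{\rm cusp}, \tag{13}$$
concentrated in degree $n$.

As in [2], a compactly supported closed form has the same de Rham class as its $L^2$ harmonic projection. So every class in (13) is represented in $\mathcal H(M)$. Since $\mathbb C[A]_{\rm cusp}$ is the right side of (2), it remains to prove the following upper bound.

**(VIII)** *The space $\mathcal H(M)$ injects into the cuspidal part of $H^n(M,M\setminus F)=H^0(F)$.*

We first introduce a local scale. Choose a weighted homogeneous norm $\nu$ on germs, of degree one under rescaling, such that some power $\nu^{2N}$ is a polynomial. Normalize it so that germs with $\nu\le1$ extend over intervals of length 2. On $M$ define
$$\lambda=(3^{2N}+\nu^{2N})^{1/2N},\qquad \mathbf y(p)=\lambda(p)^{-1}\cdot\mathbf x(p)\in\mathbf S .$$
The points with $\lambda\le\ell$, viewed in $M_\ell$, form a bounded family. Hence $\lambda$ is proper, and $\mathbf y$ stays in a compact set. Moreover $|d\log\lambda|+|d\mathbf y|\le C\lambda^{-1/2}$, so $\lambda^{1/2}$ grows at most linearly. Note also that $F=\mathbf y^{-1}(\mathbf e)$.

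Consider the groupoid
$$\mathcal G=\{(\gamma,\mathbf x)\in\mathbf G\times\mathbf S:\ {\rm Ad}_\gamma\mathbf x\in\mathbf S\}.$$
It submerses to $\mathbf S$, with fibres of real dimension $2n$. Let $\sum c_aa$ be the idempotent of $\mathbb C[\mathbf A]$ which projects to the cuspidal part, and consider the current $\sum c_a[\{a\}\times\mathbf S]$ on $\mathcal G$.

By (VII), applied to $\mathbf G$, the cuspidal part of the compactly supported cohomology of each fibre vanishes, except over $\mathbf e$. So over $\mathbf S\setminus\{\mathbf e\}$ this current equals $d\sigma$, for a $(2n-1)$-form $\sigma$ whose support is proper over the base. By passing through smooth Thom forms, we may take $\sigma$ to be smooth away from the sections $\{a\}\times\mathbf S$, and $O({\rm dist}^{1-2n})$ near them.

On the fibre product $\mathcal G\times_{\mathbf S}M$ define
$$\pi(\gamma,p)=p,\qquad\alpha(\gamma,p)=\gamma p,\qquad\kappa(\gamma,p)=\big(\lambda^{\mathbf h/2}\gamma\lambda^{-\mathbf h/2},\,\mathbf y(p)\big)\in\mathcal G,$$
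where $\lambda=\lambda(p)$. By (VI), any $\omega\in\mathcal H(M)$ is cuspidal for $\mathbf A$. With a suitable choice of sign, Stokes' theorem along the fibres gives, on $M\setminus F$,
$$B\omega=\pm\pi_*(\alpha^*\omega\wedge\kappa^*\sigma),\qquad dB\omega=\sum c_aa^*\omega=\omega. \tag{14}$$

We claim that, on the set where $\mathbf y$ lies outside a fixed neighbourhood of $\mathbf e$,
$$\|\lambda^{-1/2}B\omega\|\le C\|\omega\|. \tag{15}$$
Divide this set into pieces $\ell/2\le\lambda\le\ell$, with $\ell$ a power of 2, and view each piece in $M_\ell$. On the support of $\kappa^*\sigma$, the rescaled pair $(\gamma,\mathbf x)$ then lies in a fixed compact subset of $\mathcal G$ with $\mathbf x\ne\mathbf e$, and $p$ is bounded.

By (I), the maps $\alpha$ and $\kappa$ have bounded differentials. So does the inversion $(\gamma,p)\to(\gamma^{-1},\gamma p)$, which exchanges $\pi$ and $\alpha$. Thus $|\kappa^*\sigma|$ is uniformly integrable along the fibres of both $\pi$ and $\alpha$. Schur's test bounds the norm of $B\omega$ on the piece by that of $\omega$ on the image of the support under $\alpha$, both in the metric of $M_\ell$.

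On that image $\lambda\le C\ell$, by (I). Also $\lambda\ge\ell/C$ there. Indeed $\mathbf S$ meets the orbit of $\mathbf e$ only in $\mathbf e$, so ${\rm Ad}_\gamma\mathbf x$ stays away from $\mathbf e$, and the germ of $\gamma p$ stays away from zero. So these images have bounded overlap. Returning to the metric of $M$ and summing gives (15). We may replace $B\omega$ by its cuspidal part, which affects neither (15) nor the equation $dB\omega=\omega$.

Let $U$ be a small neighbourhood of $\mathbf e$ in $\mathbf S$. Let $\chi$ be a function of $\mathbf y$ which vanishes near $\mathbf e$ and equals 1 outside $U$. The form
$$\omega_{(1)}=\omega-d(\chi B\omega)$$
is closed, lies in $L^2$, and is supported in $W_1=\mathbf y^{-1}(\overline U)$. Carry out the same construction for $*\bar\omega$ in the complex structure $I_2$. This gives a form $\omega_{(2)}$, supported in the analogous set $W_2$.

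By (15), and since $\lambda^{1/2}$ grows at most linearly, there are no boundary terms at infinity when we integrate by parts. Hence
$$\|\omega\|^2=\int\omega_{(1)}\wedge\omega_{(2)}. \tag{16}$$

We now show that $W_1\cap W_2$ is compact if the two neighbourhoods are small enough. If not, there are points with $\lambda\to\infty$ along which $\mathbf y\to\mathbf e$ in both complex structures. View them in $M_\lambda$. Their germs have $\nu\to1$, and by convexity $R$ is bounded on $[1,\lambda-1]$. So a subsequence converges at each end to a solution on the half line, bounded at infinity. For at least one end the limit has a non-zero germ, and it has $x=e$ in both complex structures.

In this limit $T_2+iT_3$ and $T_3+iT_1$ are nilpotent. By (4) and boundedness, $\nabla T$ is square integrable at infinity. Along some sequence $s_k\to\infty$, $T$ therefore tends to a commuting triple. Nilpotency forces this triple to vanish.

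Since $x=e$, the solution is obtained from $\rho/s$ by a complex gauge transformation $g(s)$ with $g(0)=1$. In a faithful unitary representation, $\log\|g\|$ is non-negative, and it is convex by Donaldson's lemma [6]. Its derivative is at most $C(|T|+1/s)$, which tends to zero along $s_k$. So $\log\|g\|$ vanishes identically, and $g$ is unitary. The germ is then zero, which is a contradiction.

The pair $(\omega,B\omega)$ defines a cuspidal class in $H^n(M,M\setminus F)$, which depends linearly on $\omega$. Suppose that this class vanishes. Then $\omega=d\beta$ on $M$ and $B\omega=\beta+d\beta'$ on $M\setminus F$, for some forms $\beta$ and $\beta'$. It follows that
$$\omega_{(1)}=d\big(\beta-\chi B\omega+d(\chi\beta')\big),$$
and the form in brackets is supported in $W_1$. Its product with $\omega_{(2)}$ has compact support, so (16) gives $\omega=0$. The identification $H^n(M,M\setminus F)=H^0(F)$ is the Thom isomorphism. This proves (VIII).

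If $\rho$ and $\rho'$ are not conjugate, $F$ is empty and so $\mathcal H(M)=0$. If $\rho=\rho'$, then (VIII) and (13) show that the de Rham map $\mathcal H(M)\to H^n(M)_{\rm cusp}$ is an isomorphism. Every class in its image comes from compact supports. Conversely, every class coming from compact supports has a harmonic representative. This completes the proof of the theorem.

Let us finally return to monopoles. For $K={\rm SU}(r)$ with irreducible poles we have $M=M_r^0$, and $A$ is the centre $Z_r$, whose characters record the electric charge mod $r$. The cuspidal characters are exactly the faithful ones. There is thus one (anti-)self-dual normalizable harmonic $2(r-1)$ form for each electric charge mod $r$ that is prime to $r$, and no other normalizable harmonic form. This is the spectrum required in [1].

For every other choice of poles in SU($r$), and for principal poles in every simple group not of type A, the theorem shows that there is no normalizable harmonic form at all. The remaining entries of the table are the counterparts of Sen's two form for the other groups. For $G_2$, $F_4$ and $E_8$ they live on manifolds of real dimension 16, 48 and 160. These three groups have trivial centre, so their bound states are not distinguished by any electric charge. They transform instead in the sign characters of $A=S_3$, $S_4$ and $S_5$.
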